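\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\newcommand{\vol}{{\rm vol}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Expanding solitons and conical singularities]{Expanding solitons and Ricci flow on four-manifolds with isolated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we prove that the cone over any closed orientable three-manifold of positive scalar curvature is the asymptotic cone of a gradient expanding Ricci soliton on an orbifold one-handlebody. If the cone has nonnegative scalar curvature, so does the soliton. This proves a conjecture of Bamler and Chen. The main step is an excision formula for a mod $2$ count of expanding solitons. As a consequence, the Ricci flow can be started from every compact four-manifold with isolated conical singularities whose cross sections are orientable and have positive scalar curvature.
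\end{abstract}

\maketitle

\section{Introduction}

\noindent Perelman's functionals \cite{Per02} control how singularities of the Ricci flow form. From dimension four on, some of these singularities are conical \cite{FIK03}, and they occur for open sets of initial metrics \cite{KO26}. A four-dimensional Ricci flow through singularities therefore has to be restarted from a manifold with conical singularities; see the survey \cite{Bam21}.

The local model for such a restart is an expanding soliton, that is, a complete metric $g$ and a vector field $V$ satisfying
\begin{equation}\label{eqn: soliton}
Q(g,V):=\Ric_g+\tfrac12 g-\tfrac12\mathcal{L}_Vg=0 .
\end{equation}
The soliton is gradient if $V$ is a gradient. It generates a self-similar Ricci flow. If $(g,V)$ is asymptotic to a cone $\gamma=dr^2+r^2\hat g$ with the vector field $\frac r2\partial_r$, then this flow comes out of the cone at time zero. In dimension four, $R_\gamma=r^{-2}(R_{\hat g}-6)$.

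In \cite{DW18,DW20,DW22}, Dai and Wang developed Perelman's functionals on manifolds with isolated and non-isolated conical singularities. For an isolated singularity in dimension four their hypothesis is $R_{\hat g}>2$. In \cite{Ozu20}, Ozuch related the finiteness of the entropy of a cone to the $\lambda$-functional of its cross section. In \cite{Ver21}, Vertman constructed flows that keep the singularities. These works leave open whether there is a Ricci flow that resolves them. In \cite{GS18}, Gianniotis and Schulze found one for cones of positive curvature operator, using the solitons of Deruelle \cite{Der16}, and Lavoyer \cite{Lav23} treated such singularities along a closed curve. Solitons coming out of K\"ahler cones were constructed in \cite{CD20}.

In \cite{BC23}, Bamler and Chen introduced a degree theory for four-dimensional expanding solitons. They used it to find a soliton for each cone of nonnegative scalar curvature over $S^3/\Gamma$, and they conjectured in \cite[\S1.4]{BC23} that the same holds for every orientable cross section. Over $S^2\times S^1$, symmetric solitons are known by ODE methods \cite{NW23,Raj25}. In this paper, we prove the conjecture, under a weaker curvature assumption, and we use it to start the Ricci flow from compact four-manifolds with conical singularities.

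\subsection{Expanding solitons coming out of four-dimensional cones}
By a {\em handlebody} we mean a boundary connected sum
\[
D^4/\Gamma_1\,\natural\cdots\natural\,D^4/\Gamma_k\,\natural\,(S^1\times D^3)\,\natural\cdots\natural\,(S^1\times D^3),
\]
where each finite group $\Gamma_i\subset SO(4)$ acts freely on $S^3$. Our main result is the following.

\begin{thm}\label{thm: main}
Let $(N,\hat g)$ be a closed connected orientable Riemannian three-manifold with $R_{\hat g}>0$. Then there is a complete gradient expanding soliton, on the interior of a handlebody, which is asymptotic to the cone over $(N,\hat g)$ in the sense of Definition $\ref{defn: configuration}$ below. If the cone has nonnegative scalar curvature, the soliton can be chosen with nonnegative scalar curvature.
\end{thm}

\begin{remark}
The case $R_{\hat g}\geq6$ is the conjecture of Bamler and Chen, including the predicted diffeomorphism type. They also ask whether their curvature assumption can be relaxed. Theorem \ref{thm: main} covers the whole range $R_{\hat g}>2$ of Dai and Wang. It also covers arbitrarily wide cones, whose entropy is $-\infty$ by \cite{Ozu20}.
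\end{remark}

\begin{remark}
We do not impose the gradient condition during the proof. Proposition \ref{prop: gradient} shows, by a short argument, that every asymptotically conical soliton is gradient. For smooth cross sections this answers another question of \cite{BC23}, where the gradient solitons were shown to form a union of components.
\end{remark}

\subsection{The degree of a boundary connected sum}
Following the idea of \cite{BC23}, we count solitons. For the admissible fillings $X$ of $N$ in Definition \ref{defn: filling} we define a count $\deg(X,\hat g)\in\Z/2$. The construction is self-contained, because it must also apply to an auxiliary nonlocal equation.

\begin{thm}[Theorem \ref{thm: degree} below]\label{thm: degree intro}
Let $(N,\hat g)$ be as above, with $R_{\hat g}\geq6$. Then $\sum_X\deg(X,\hat g)=1$, and $\deg(X,\hat g)=0$ unless $X$ is a handlebody.
\end{thm}

Over $S^3/\Gamma$ one can compute the degree at the flat cone. Over a connected sum there is no explicit model. If we join two flat cones by a thin neck, then the solitons contain a neckpinch, and we do not know that they are unique or nondegenerate there. Our proof never analyzes this region. We show instead that the solitons are almost flat away from the necks. In the flat part we switch off the interaction between the two sides of a hyperplane, by a homotopy of the equation. The result is an excision formula, Theorem \ref{thm: excision}, for the behavior of the degree when a one-handle is attached.

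\subsection{Ricci flow on manifolds with isolated conical singularities}
As in \cite{DW22}, a metric has an isolated conical singularity if near the singular point it has the form $\gamma+h$, where $|r^k\nabla^kh|_\gamma=O(r^\alpha)$ for some $\alpha>0$ and all $k\ge0$.

\begin{thm}\label{thm: flow}
Let $(M^4,g)$ be a compact manifold with isolated conical singularities whose cross sections are connected, orientable and of positive scalar curvature. Then there is a Ricci flow $g(t)$, $0<t\leq T$, with $|\Rm|\leq C/t$, on a closed orbifold obtained by replacing each singular point with a handlebody. As $t\to0$, it converges to $(M,g)$ in the Gromov--Hausdorff sense, and smoothly on the regular part of $M$.
\end{thm}

\begin{remark}
The solitons of Theorem \ref{thm: main} may be unstable, so the stability argument of \cite{GS18} is not available. We make no claim of uniqueness, either for the solitons or for the flow; compare \cite{DOS26}. Non-isolated singularities are not treated here.
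\end{remark}

\subsection{Organization of the paper}
In \S\ref{section: setup}, we define asymptotically conical configurations and recall the linear theory. In \S\ref{section: estimates}, we derive maximum principle estimates for approximate solitons. In \S\ref{section: compactness}, we prove a local pseudolocality lemma and a compactness theorem. In \S\ref{section: degree}, we define the degree and compute it for space forms. In \S\ref{section: excision}, we prove the excision formula. Theorems \ref{thm: main} and \ref{thm: degree intro} are proved in \S\ref{section: existence}, and Theorem \ref{thm: flow} in \S\ref{section: flow}.

\section{Asymptotically conical orbifolds and weighted Sobolev spaces}\label{section: setup}

\noindent Throughout, $(N,\hat g)$ is a closed orientable three-manifold of positive scalar curvature, possibly disconnected. We write $\gamma=dr^2+r^2\hat g$ and $V_0=\frac r2\partial_r$ on $C(N)=(0,\infty)\times N$.

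\begin{defn}\label{defn: filling}
A filling of $N$ is a compact four-orbifold with isolated interior singular points and boundary $N$, up to diffeomorphisms that fix $N$. It is admissible if, for each component, the boundary is connected, its fundamental group maps isomorphically to the orbifold fundamental group, and the universal orbifold cover is a contractible manifold.
\end{defn}

We use the same letter $X$ for a filling and its interior. We identify the end of $X$ with the end of $C(N)$ by a collar, and extend $r$ to a positive function. By \cite{Per03}, each component of $N$ is a connected sum of spherical space forms and copies of $S^2\times S^1$. Its fundamental group is thus virtually free. Hence an admissible filling is orientable and has a finite cover which is a manifold.

Let $\cS$ be the Fr\'echet space of smooth tensors that decay, with all derivatives, faster than any power of $r$. The Ricci flow equation determines a formal power series $\sum t^j\gamma_j$ with $\gamma_0=\gamma$. By scaling, $\mathcal{L}_{V_0}\gamma_j=(1-j)\gamma_j$, so $|\nabla^i\gamma_j|=O(r^{-2j-i})$. Let $g_\gamma$ be a Borel sum of $\sum\gamma_j$ at infinity, chosen to vary smoothly in families. Then $Q(g_\gamma,V_0)\in\cS$; compare \cite{LW17}.

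\begin{defn}\label{defn: configuration}
A configuration over $(N,\hat g)$ is a triple $c=(X,g,V)$, where $X$ is an admissible filling, and $g-g_\gamma$ and $V-V_0$ lie in $\cS$ on the end. It is a soliton asymptotic to the cone if $Q(c)=0$. Two configurations are identified if they differ by a diffeomorphism whose displacement on the end lies in $\cS$.
\end{defn}

Convergence of configurations means convergence in $\cS$ of suitable representatives. In particular the filling is locally constant.

\subsection{The linear theory}
Put $\Delta_V=\Delta+\nabla_V$. Let $H^k_a$ be the space of tensors with $r^a\nabla^jh\in L^2$ for $j\leq k$, and let $D^k_a=\{h\in H^{k+2}_a\mid\nabla_Vh\in H^k_a\}$. The next lemma is a Sobolev version of results in \cite{Der16,BC23}.

\begin{lem}\label{lem: linear}
Let $L=\Delta_V+L_0$, where the endomorphism $L_0$ tends to zero at infinity with all derivatives. For $k,a\geq0$ and ${\rm Re}\,\mu\geq0$, the operator $L-\mu:D^k_a\to H^k_a$ is Fredholm of index zero, and
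\begin{equation}\label{eqn: linear}
\|h\|_{H^{k+2}_a}\leq C\big(\|(L-\mu)h\|_{H^k_a}+\|h\|_{L^2(K)}\big),
\end{equation}
where $C$ and the compact set $K$ do not depend on $\mu$. If $h\in D^k_a$ and $(L-\mu)h\in\cS$, then $h\in\cS$.
\end{lem}

\begin{proof}
Since $\dv V\to2$ and $V(\log r)\to\frac12$, integration by parts gives
\[
-{\rm Re}\int r^{2a}\langle(L-\mu)h,h\rangle\geq\int r^{2a}\big(|\nabla h|^2+\tfrac12|h|^2\big)-C\int_K|h|^2 .
\]
It is justified by cutoffs depending on $r/r_1$, whose derivatives along $V$ stay bounded as $r_1\to\infty$. Thus $L-\mu-\varphi$ is coercive for some compactly supported $\varphi\geq0$, and it is inverted by solving Dirichlet problems on an exhaustion. The tensors $\nabla V$ and $\Rm*V$ are bounded with all derivatives. We may therefore differentiate the equation $k+1$ times and repeat the estimate. This gives \eqref{eqn: linear} and shows that $L-\mu-\varphi:D^k_a\to H^k_a$ is an isomorphism. Multiplication by $\varphi$ is compact. The last statement follows by varying $k$ and $a$.
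\end{proof}

For a smooth function $\chi$ on $N$, solve the heat equation formally along $\sum t^j\gamma_j$, with initial values $r^2/4$ and $r\chi$. Take Borel sums at $t=1$, and correct them by Lemma \ref{lem: linear}; the kernels vanish by the maximum principle. We obtain unique functions $v$ and $y_\chi$ on $X$ with
\begin{equation}\label{eqn: v and y}
\begin{aligned}
\Delta_Vv&=v, & v&=r^2/4+O(1),\\
\Delta_Vy_\chi&=\tfrac12y_\chi, & y_\chi&=r\chi+O(r^{-1}).
\end{aligned}
\end{equation}
Their expansions can be differentiated, and they depend continuously on $c$. Considering the maximum of $f-\epsilon v$, we see that for a constant $A$,
\begin{equation}\label{eqn: MP}
(\Delta_V-1)f\geq-A\ \text{ and }\ f\leq o(r^2)\quad\Longrightarrow\quad f\leq A .
\end{equation}

\subsection{The spacetime of a configuration}\label{subsect: spacetime}
On $X\times(0,\infty)$ we take the metrics $g(t)=tg$ and the time vector field $\partial_t-V/t$. We call its integral curves worldlines, and from now on $\partial_t$ denotes differentiation along them. Then $\partial_tg(t)=-2\Ric+2Q(c)$, and $Y_\chi=\sqrt t\,y_\chi$ solves the heat equation.

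On the end, give the point $(x/\sqrt t,t)$ the coordinates $(x,t)$, where $x\in C(N)$. This attaches $C(N)$ as the slice $t=0$. The metric, the time vector field and $Y_\chi$ extend smoothly, with $g(0)=\gamma$ and $Y_\chi(\cdot,0)=r\chi$. By scaling, the worldline starting at $x$ is $t\mapsto\iota(x/\sqrt t)$ for an embedding $\iota:C(N)\to X$. It satisfies $\iota^*V=V_0$, and its displacement at infinity lies in $\cS$.

A tensor lies in $\cS$ exactly when its self-similar extension is smooth and vanishes to infinite order at $t=0$. For solutions of the elliptic equations below, we can therefore obtain estimates in $\cS$ by extending by zero to $t<0$ and using interior parabolic estimates.

\section{Maximum principle estimates}\label{section: estimates}

\noindent In this section, we derive the basic estimates for solitons. With \S\ref{section: excision} in mind, we allow a small error $\sigma=Q(c)$. We call $c$ an {\em $\eta$-soliton} if
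\[
(1+|V|^2)\big(|\Rm|+|\sigma|+|\nabla\sigma|+|\nabla^2\sigma|\big)\leq\eta\quad\text{on }\supp\sigma .
\]
Here $\eta\geq0$ is always smaller than a universal constant, and $\eta=0$ means that $c$ is a soliton. In this section $C$ is universal.

Let $\mathcal D=-(dd^*+d^*d)+\mathcal L_V$ on one-forms, so that $\mathcal Dd=d\Delta_V$. The Bochner formula reads
\begin{equation}\label{eqn: Bochner}
\Delta_V|\omega|^2=2|\nabla\omega|^2+2\langle\mathcal D\omega,\omega\rangle-|\omega|^2+2\sigma(\omega,\omega).
\end{equation}
The Bianchi identity gives $\Delta V+\Ric(V)=d\tr\sigma-2\dv\sigma$. Hence the one-form dual to $V$ satisfies
\begin{equation}\label{eqn: DV}
\mathcal DV^\flat=V^\flat-2\sigma(V)+d\tr\sigma-2\dv\sigma=V^\flat+O\big(\eta(1+|V|^2)^{-1/2}\big).
\end{equation}
The variation formula for the scalar curvature, applied to $\mathcal L_Vg$, gives
\begin{equation}\label{eqn: R}
\Delta_VR=-R-2|\Ric|^2+O(\eta).
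\end{equation}
The error terms vanish outside $\supp\sigma$. For a soliton, \eqref{eqn: R} and the strong maximum principle give $R>-2$.

\begin{prop}\label{prop: gradient}
On an $\eta$-soliton,
\[
|V-\nabla v|+\big||V|^2+R+2-v\big|\leq C\eta .
\]
In particular every soliton is gradient, with
\begin{equation}\label{eqn: gradient identities}
V=\nabla v,\qquad \Delta v=R+2=v-|\nabla v|^2 .
\end{equation}
\end{prop}

\begin{proof}
The form $W=V^\flat-dv$ tends to zero at infinity. Since $\mathcal Ddv=dv$, equations \eqref{eqn: Bochner} and \eqref{eqn: DV} give
\[
(\Delta_V-1)|W|^2\geq2|\nabla W|^2-C\eta(|W|+|W|^2).
\]
At a maximum we find $|W|\leq C\eta$. Let $u=|V|^2+R+2$, and let $A$ be the skew part of $\nabla V$, so that $|A|\leq|\nabla W|$. By \eqref{eqn: Bochner}--\eqref{eqn: R},
\[
(\Delta_V-1)u=2|\nabla V|^2-2|\Ric+\tfrac12g|^2+O(\eta)=2|A|^2+O(\eta).
\]
Now apply \eqref{eqn: MP} to $u-v$ and to $v-u+|W|^2$.
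\end{proof}

The next estimate makes the condition $R\geq-\frac1{20}$ both open and closed.

\begin{prop}\label{prop: scalar}
There is a universal $\eta_0>0$ with the following property. Let $c$ be an $\eta$-soliton with $R\geq-\frac1{20}$ and $R_{\hat g}\geq6-\delta$, where $0\le\eta,\delta\leq\eta_0$. Then
\[
v\geq\tfrac{19}{10},\qquad|\nabla v|^2\leq v-\tfrac14,\qquad R\geq-\frac{C(\eta+\delta)}v\geq-\tfrac1{40}.
\]
\end{prop}

\begin{proof}
The first bound follows from Proposition \ref{prop: gradient}. For $1<\kappa<2$, consider a maximum of $|\nabla v|^2-\kappa v$. If $\nabla v=0$ there, the maximum is less than $-1$. Otherwise $\kappa/2$ is an eigenvalue of $\nabla^2v$, and \eqref{eqn: Bochner} gives
\[
0\geq|\nabla v|^2-\kappa v+\tfrac12-C\eta .
\]
Letting $\kappa\to1$ proves the second bound.

Next we construct a barrier. Let $b$ solve $(v-\frac14)b'+(v-1)b=1$ on $[\frac{19}{10},\infty)$, with a large initial value. Then $b>0$, and $D=vb'+b$ satisfies
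\[
D=-(v-\tfrac14)b''=\frac{v-(v^2-2v+\frac14)b}{v-\frac14}.
\]
So $D<0$ initially. At a zero of $D$ we would have $D'=2b'=-2b/v<0$. Hence $D<0$ everywhere. It follows that $b$ is convex and decreasing, and that $vb$ is decreasing. The function $b=b(v)$ on $X$ therefore satisfies
\begin{equation}\label{eqn: barrier}
v^{-1}\leq b\leq Cv^{-1},\qquad\Delta_Vb\leq(v-\tfrac14)b''+vb'=-b .
\end{equation}
Outside $\supp\sigma$ we have $(\Delta_V+1)R\leq0$. So there $R/b$ obeys the minimum principle wherever it is negative. It is at least $-C\eta$ on $\supp\sigma$, and its lower limit at infinity is at least $-\delta$. This proves the third bound.
\end{proof}

We call a configuration {\em tame} if either it is as in Proposition \ref{prop: scalar}, or it is a soliton with $v\geq\Lambda^{-1}$ and $vR\geq-\Lambda$ for a given constant $\Lambda$. Taking $\Lambda$ large, we have in both cases
\begin{equation}\label{eqn: tame}
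v\geq\Lambda^{-1},\qquad vR\geq-\Lambda,\qquad|\nabla v|^2\leq v,\qquad|V|^2\leq v .
\end{equation}
The last estimate of the following lemma is in the spirit of \cite{BZ17}.

\begin{lem}\label{lem: y}
Let $c$ be tame, and let $y=y_\chi$ with $\chi^2+|d\chi|^2\leq K$. Then
\[
|\nabla y|^2\leq(1+C\eta)K,\qquad y^2\leq C_Kv,\qquad|\Delta y|^2\leq C_K(R+3).
\]
\end{lem}

\begin{proof}
If $\eta=0$, the terms containing $b$ below are absent. Let $M=\sup|\nabla y|^2$. By \eqref{eqn: Bochner} and \eqref{eqn: barrier}, the function $|\nabla y|^2-C\eta Mb$ is $\Delta_V$-subharmonic. So it is at most $K$, which gives the first bound.

On $X\times\R$, with coordinate $a$ on $\R$, consider $\mathcal P=\Delta_V+\frac a2\partial_a-1$ and
\[
F=|V+a\nabla y|^2-(v+ay+Ka^2)-C\eta(1+Ma^2b).
\]
The operator $\mathcal P$ annihilates $v$, $ay$ and $a^2$. By \eqref{eqn: Bochner} and \eqref{eqn: DV},
\[
\mathcal P|V+a\nabla y|^2\geq-C\eta(1+Ma^2/v).
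\]
So $\mathcal PF\geq0$ by \eqref{eqn: barrier}. The preceding paragraph and \eqref{eqn: v and y} give $F\leq o(v+a^2)$ at infinity. The maximum principle for $F-\epsilon(v+a^2)$ then shows $F\leq0$. As $y-2Vy=2\Delta y$, both
\[
v+C\eta+ay+C_Ka^2\quad\text{and}\quad v-|V|^2+C\eta+2a\Delta y+C_Ka^2
\]
are nonnegative for all $a$. Take discriminants and use Proposition \ref{prop: gradient}.
\end{proof}

\section{Compactness}\label{section: compactness}

\noindent In this section, we show that the tame solitons over a compact family of cross sections form a compact set.

\subsection{Estimates at infinity}
The spacetimes of \S\ref{section: excision} are Ricci flows only on an open subset, so Perelman's pseudolocality theorem does not apply to them directly. We prove a local substitute. The reduced distance was used for a similar purpose in \cite{CZ23}. For its standard properties we refer to \cite[\S7]{Per02} and \cite{KL08}.

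\begin{lem}\label{lem: pseudolocality}
Consider a smooth four-dimensional Ricci flow spacetime, possibly incomplete, with $0\leq t\leq1$. Let $\zeta$ be a positive locally Lipschitz function on it such that $\{\zeta\geq a\}$ is compact for each $a>0$. Suppose that
\[
R\geq-\Lambda,\qquad|\nabla\zeta|\leq\Lambda,\qquad|\partial_t\zeta|^2\leq\Lambda(|R|+t^{-1}).
\]
Suppose also that the initial slice is an open subset of a complete manifold with $|\Rm|\leq\Lambda$ and injectivity radius at least $\Lambda^{-1}$. Then $|\Rm|\leq C$ on $\{\zeta\geq1,\ t\leq C^{-1}\}$, where $C=C(\Lambda)$.
\end{lem}

\begin{proof}
We first show that $|\Rm|<1/t$ on $\{\zeta\geq\frac12,\ t\leq T\}$ for some $T=T(\Lambda)$. Suppose not, and take a sequence of counterexamples with $T\to0$.

\noindent{\bf Step 1. Choice of a point.}
Maximize $(\zeta-\frac14)^2|\Rm|$ on the compact set $\{\zeta\geq\frac14,\ t\leq T,\ t|\Rm|\geq1\}$. Let $p$ be a maximum point, at time $t_0$, and put $q=|\Rm|(p)$ and $d=\zeta(p)-\frac14$. Then $d^2q\to\infty$. On
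\[
\{\zeta\geq\tfrac14+\tfrac d2,\ \ t_0-\tfrac1{2q}\leq t\leq t_0\}
\]
we have $|\Rm|\leq4q$ and $|\partial_t\zeta|\leq C\sqrt q$. After rescaling by $q$, this set contains backward parabolic neighborhoods of $p$ of duration $\frac12$ whose radii tend to infinity.

\noindent{\bf Step 2. The reduced volume.}
Let $\tau=t_0-t$. Along a backward curve from $p$ of $\mathcal L$-length at most $1$, the Cauchy--Schwarz inequality bounds the change of $\zeta$ by
\[
C\int\big(|\dot x|+\sqrt{R+\Lambda}+t^{-1/2}\big)d\tau\leq Ct_0^{1/4}.
\]
Such curves therefore stay in the compact set $\{\zeta\geq\frac18\}$. So minimizers exist, and Perelman's inequalities for the reduced distance $\ell$ hold, wherever the $\mathcal L$-distance is less than $1$. In particular $\min\ell\leq2$ on each slice. Let $f$ be $\ell$ on the initial slice, and let $A=t_0^{-1/4}$. Then $f\geq-1$, and
\[
t_0(2\Delta f-|\nabla f|^2+R)+f-4\leq0
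\]
in the sense of distributions, near the nonempty compact set $\{f\leq2A\}$. Put $d\nu=(4\pi t_0)^{-2}e^{-f}d\vol$. For Lipschitz $w=w(f)\geq0$ vanishing for $f\geq2A$, we get
\begin{equation}\label{eqn: tested}
\int\big[t_0(w-2w')|\nabla f|^2+(t_0R+f-4)w\big]d\nu\leq0 .
\end{equation}
Let $m=\nu\{f<2A\}$. Let nonincreasing functions $w$ tend to the indicator function of $\{f<2A\}$. This shows that
\[
\int_{\{f<2A\}}(t_0|\nabla f|^2+f+1)\,d\nu\leq6m .
\]
Next take $w=\xi^2$, where $\xi$ equals $1$ for $f\leq A$ and decreases linearly to $0$ at $2A$. For $\phi=\xi(f)(4\pi t_0)^{-1}e^{-f/2}$, the last two inequalities give $m':=\int\phi^2=(1-o(1))m$ and
\[
\int\big[t_0(4|\nabla\phi|^2+R\phi^2)-\phi^2\log\phi^2-(4+2\log4\pi t_0)\phi^2\big]\leq Cm/A .
\]
On a manifold of bounded geometry, the logarithmic Sobolev inequality becomes Euclidean as the scale $t_0$ tends to zero. So the left side is at least $-m'(\log m'+o(1))$. We conclude that $m\geq1-o(1)$.

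\noindent{\bf Step 3. The limit.}
The reduced volume element is nonincreasing along minimizing $\mathcal L$-geodesics, and it is bounded by the Gaussian density of the initial vector. So at each $\tau\leq\frac1{4q}$, the geodesics with bounded initial vectors carry reduced volume as close to $1$ as we like. By Step 1 and Shi's estimates, they stay at bounded rescaled distance from $p$. Thus the rescaled flows are noncollapsed. They subconverge to a complete flow of bounded curvature whose reduced volume equals $1$. Such a flow is flat, which contradicts $|\Rm|(p)=q$.

We now have $|\partial_t\zeta|\leq Ct^{-1/2}$ on $\{\zeta\geq\frac12\}$. For a short time, the worldlines starting in $\{\zeta>0.6\}$ therefore form a Ricci flow with $|\Rm|\leq1/t$ that contains $\{\zeta\geq0.7\}$. We apply the local estimate of B.-L. Chen \cite{Che09}, in the form of \cite[Lemma 8.2]{ST22}. It states that if the balls $B_t(x,\rho)$ are relatively compact, $|\Rm|\leq1/t$ on them, and $|\Rm|\leq\rho^{-2}$ on $B_0(x,\rho)$, then $|\Rm|(x,t)\leq C\rho^{-2}$. This completes the proof.
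\end{proof}

\begin{lem}\label{lem: end}
Let $c$ be a tame soliton and $p\in N$. In worldline coordinates, $g(t)$ has $C^\infty$ bounds on $U\times[0,T]$ for a neighborhood $U$ of $(1,p)$ in $C(N)$. Here $U$, $T$ and the bounds depend only on $\Lambda$ and on the geometry of $\hat g$ in a fixed ball around $p$.
\end{lem}

\begin{proof}
Pass to a finite manifold cover. Let $\chi$ be a bump function in the ball with $\chi(p)=1$, and let $Y_{\bf 1}$ correspond to the constant function $1$. Put
\[
\zeta=\min\{4Y_\chi-2,\ 4-Y_{\bf 1}\}.
\]
On $\{\zeta>0\}$, Lemma \ref{lem: y} gives $tv\geq C^{-1}$, so $R_{g(t)}\geq-C$ by \eqref{eqn: tame}. Since $\partial_tY_\chi=t^{-1/2}\Delta y_\chi$, the same lemma gives the required bounds for the derivatives of $\zeta$. So Lemma \ref{lem: pseudolocality} applies. The higher derivatives are bounded by Shi's local estimates with smooth initial data \cite[Theorem 3.29]{MT07}.
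\end{proof}

\subsection{Interior estimates}
As in \cite{And08,BC23}, the topology of the filling rules out bubbles.

\begin{lem}\label{lem: ALE}
Let $Z$ be a complete Ricci flat four-manifold with Euclidean volume growth. If every compact domain of $Z$ embeds in a contractible four-manifold, then $Z$ is flat.
\end{lem}

\begin{proof}
By \cite{CN15,BKN89}, $Z$ is ALE, with link $\Sigma=S^3/G$. If $G$ is trivial, then $Z$ is flat by volume comparison. Suppose that $G$ is nontrivial. Embed a large core $Z_0$ in a contractible manifold, with complement $Z_1$. Then $H_j(\Sigma)\cong H_j(Z_0)\oplus H_j(Z_1)$ for $j\geq1$. So $H_2(Z_0)=0$, the group $A=H_1(Z_0)$ is finite, and $Z$ has Euler characteristic $1$ and signature $0$. Moreover $H_2(Z_0,\Sigma)\cong H^2(Z_0)\cong A$, and the sequence
\[
0\to H_2(Z_0,\Sigma)\to H_1(\Sigma)\to H_1(Z_0)\to0
\]
splits. Hence $H_1(\Sigma)\cong A\oplus A$.

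The first homology of a spherical space form is cyclic, except for $G=Q_{8k}\times\Z_l$ with $l$ odd, where it is $\Z_2^2\times\Z_l$. So $G$ is $Q_{8k}$ or the binary icosahedral group. For a suitable orientation, $G\subset SU(2)$ is of type $D_m$ or $E_m$ with $m\geq4$. The Gauss--Bonnet and signature formulas \cite{Nak90} give, for each Ricci flat ALE space with this link,
\[
2\chi-\frac2{|G|}\pm3\big({\rm sign}-\eta(\Sigma)\big)=\frac1{2\pi^2}\int|W^\pm|^2 .
\]
Kronheimer's space \cite{Kro89} has $W^+=0$, $\chi=1+m$ and signature $-m$. Therefore $3\eta(\Sigma)=2-m-2/|G|$. For $Z$, the formula with the lower sign now gives $4-m-4/|G|\geq0$, a contradiction.
\end{proof}

\begin{lem}\label{lem: pointed}
Let $c_i$ be tame solitons with a common $\Lambda$. If $v(p_i)\leq C$ and $\vol B(p_i,1)\geq C^{-1}$, then $(X_i,g_i,V_i,p_i)$ subconverges smoothly to a complete orbifold solution of \eqref{eqn: soliton}.
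\end{lem}

\begin{proof}
By \eqref{eqn: tame}, $|V|$ is bounded at bounded distance from $p_i$. Let $d$ be the distance from a point and $H=\Delta d$. Along a minimizing geodesic,
\[
H'\leq-H^2/3-\langle V,\nabla d\rangle'+1 .
\]
Multiply by $d^2$ and integrate, using only the last unit of the geodesic if $d>1$. We get
\begin{equation}\label{eqn: comparison}
\Delta d\leq\frac3{\min\{d,1\}}+2\sup|V|+1,
\end{equation}
where the supremum is taken along the geodesic. So small balls at bounded distance from $p_i$ are uniformly noncollapsed. The same then holds in the universal covers.

In harmonic coordinates, \eqref{eqn: soliton} and $\Delta V=-\Ric(V)$ form an elliptic system. Bounds for $\Rm$ and $V$ thus give bounds for all derivatives. If the curvature were unbounded at bounded distance, point picking in the universal covers would give a complete nonflat smooth limit with Euclidean volume growth. The rescaled vector fields tend to zero, so the limit is Ricci flat. This contradicts Lemma \ref{lem: ALE}. We conclude by the compactness theorem for orbifolds \cite{KL14}.
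\end{proof}

\begin{prop}\label{prop: compactness}
Over a smooth compact one-parameter family of metrics on $N$, every sequence of tame solitons with a common $\Lambda$ has a convergent subsequence.
\end{prop}

\begin{proof}
By Lemma \ref{lem: end} and Taylor's formula at $t=0$, the tensors $\iota^*g-g_\gamma$ are bounded in $\cS$ on $\{r\geq r_0\}$, for a uniform $r_0$. Let $K$ be the complement of $\iota\{r>r_0\}$. By Proposition \ref{prop: gradient}, $v\leq C$ on $\partial K$. Since $\Delta_Vv>0$, it follows that $|V|^2\leq v\leq C$ on $K$.

Suppose that $B(p,D)\subset K$, and let $d$ be the distance from $p$. By \eqref{eqn: comparison} and $\Delta_Vv\geq\Lambda^{-1}$, the function $v-\epsilon\sqrt{1+d^2}$ is $\Delta_V$-subharmonic on this ball, for a uniform $\epsilon>0$. Its maximum lies on the boundary, so $D\leq C$. Thus every point of $K$ is at bounded distance from $\partial K$, and Lemma \ref{lem: pointed} gives smooth convergence near $K$. We may choose the identifications to agree with $\iota$ on the end. The convergence is then in $\cS$.
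\end{proof}

\section{The degree}\label{section: degree}

\noindent In this section, we define the mod $2$ count of solitons and compute it for spherical space forms. We fix large $k$ and $a$.

\subsection{Definition of the degree}\label{subsect: degree}
Let $\bar c=(X,\bar g,\bar V)$ be an $\eta$-soliton. For $c$ near $\bar c$, consider the harmonic map equation
\begin{equation}\label{eqn: gauge}
\Delta_{g,\bar g}\phi+d\phi(V)=\bar V\circ\phi .
\end{equation}
Its linearization at $(\bar c,{\rm id})$ is $\Delta_{\bar V}-\frac12+\bar\sigma-A$, where $A$ is the skew part of $\nabla\bar V$. This operator is invertible by Lemma \ref{lem: linear} and the maximum principle. So \eqref{eqn: gauge} has a unique solution near the identity, and its displacement lies in $\cS$. Pushing $c$ forward by $\phi$ puts it in the DeTurck slice
\[
V^l=\bar V^l+g^{ij}(\Gamma^l_{ij}-\bar\Gamma^l_{ij}).
\]
An identification between two configurations is an isometry, and on the end it is determined by the maps $\iota$. So identifications between convergent sequences subconverge, and configurations have no automorphisms. Hence the space of configurations is Hausdorff, and the slice is a chart for it.

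On the slice, $Q$ is a smooth map from a neighborhood of zero in $D^k_a$ to $H^k_a$. Its linearization is $-\frac12L$, with $L$ as in Lemma \ref{lem: linear}. If the cross section varies, we add a cutoff of the change in $g_\gamma$ to $\bar g$.

Let $Z$ be a compact open subset of the set of solitons. Choose an embedding $\Psi$ of $N$ in the unit sphere of some $\R^m$. The map $y_\Psi:X\to\R^m$ is proper, and it is an embedding near infinity. Let $E$ be a finite dimensional space of smooth compactly supported symmetric tensors on $\R^m$, and put
\[
\mathcal M_E=\{(c,e)\mid e\in E,\ Q(c)=y_\Psi^*e\}.
\]
By \S\ref{subsect: spacetime}, solutions in $D^k_a$ lie in $\cS$, and the two topologies agree on them. An element of the cokernel of $L$ that annihilates all tensors $y_\Psi^*e$ vanishes near infinity. By unique continuation it is zero. Since $Z$ is compact, we can choose $E$ {\em transverse}, which means that the linearization in $(c,e)$ is onto along $Z$. Near $Z\times\{0\}$, the set $\mathcal M_E$ is then a topological manifold of dimension $\dim E$, and the projection to $E$ is smooth in each slice.

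We define $\deg Z\in\Z/2$ as the local degree over $0$ of this projection. It is the parity of the number of solutions near $Z$ for a small generic $e$. It does not change when $E$ is enlarged, because a regular value stays regular. For the same reason, any other transverse family of perturbations that is natural in $c$ and smooth in the slices gives the same number. The degree is additive in $Z$, and multiplicative over the components of $N$.

Finally, let $Z$ be compact and open in the set of solutions of a family of problems parametrized by $s\in[0,1]$. We can choose $E$ transverse for all $s$. Then $\mathcal M_E$ is a cobordism near $Z$, and so
\begin{equation}\label{eqn: homotopy}
\deg Z_0=\deg Z_1 .
\end{equation}

\begin{defn}
For $R_{\hat g}\geq6-\eta_0$ and an admissible filling $X$, let $\deg(X,\hat g)$ be the degree of the set of solitons on $X$ with $R\geq-\frac1{20}$.
\end{defn}

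By Propositions \ref{prop: scalar} and \ref{prop: compactness}, this set is compact and open, and it is empty for all but finitely many $X$. By \eqref{eqn: homotopy}, $\deg(X,\hat g)$ is constant along paths of metrics with $R_{\hat g}\geq6-\eta_0$.

\subsection{Spherical space forms}
The next lemma is an analogue for solitons of Llarull's theorem \cite{Lla98}. We write $|S^3|$ for the volume of the unit sphere.

\begin{lem}\label{lem: volume}
Let $c$ be a soliton with $R\geq-\frac1{20}$ and $R_{\hat g}\geq6-\delta$, where $0\leq\delta\leq\eta_0$. Let $\psi:N\to S^3$ be a smooth map with $\|d\psi\|\leq1+\delta$, of degree $m\in\{1,2\}$. Suppose that $\vol N\leq m|S^3|+\delta$. Then $y=y_\psi:X\to\R^4$ satisfies
\[
\|dy\|\leq1+\delta,\qquad\int_Xv^{-3}\big((1+\delta)^4-\det dy\big)\leq C\delta .
\]
\end{lem}

\begin{proof}
The bound for the operator norm is Lemma \ref{lem: y}. It gives
\[
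(\Delta_V-1)(4v-|y|^2)=-2|dy|^2\geq-8(1+\delta)^2 .
\]
So $v\leq(1+\delta)^2(2+|y|^2/4)$ by \eqref{eqn: MP}. Since $y$ is proper of degree $m$,
\begin{equation}\label{eqn: lower}
\int_X(2+|y|^2/4)^{-3}\det dy=m\int_{\R^4}(2+|x|^2/4)^{-3}=2m|S^3| .
\end{equation}
On the other hand, \eqref{eqn: gradient identities} and Proposition \ref{prop: scalar} give
\[
\dv(v^{-2}\nabla v)=v^{-2}R+2v^{-3}(R+2)\geq(4-C\delta)v^{-3}.
\]
The flux at infinity is $8\vol N$. So $\int v^{-3}\leq2m|S^3|+C\delta$, after decreasing $\eta_0$ if necessary. Put $w=(1+\delta)^{-6}(2+|y|^2/4)^{-3}$, so that $w\leq v^{-3}$. Comparing with \eqref{eqn: lower}, we see that both $\int(v^{-3}-w)$ and $\int w((1+\delta)^4-\det dy)$ are at most $C\delta$. The lemma follows.
\end{proof}

We recover the computation of \cite{BC23} in our setting.

\begin{cor}\label{cor: space form}
For the unit round metric on $S^3/\Gamma$, the degree is $1$ for $D^4/\Gamma$ and $0$ for every other admissible filling.
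\end{cor}

\begin{proof}
Apply Lemma \ref{lem: volume} with $\delta=0$ to the universal cover of a soliton. Then $y$ is a local isometry from a complete manifold to $\R^4$, hence an isometry. It is $\Gamma$-equivariant by uniqueness, and $Vy=y/2$. So the only soliton is the Gaussian soliton on $\R^4/\Gamma$. There $L$ is
\[
\Delta_0:=\Delta_{\R^4}+\tfrac12x\cdot\partial,
\]
which is invertible by the maximum principle.
\end{proof}

\section{The excision formula}\label{section: excision}

\noindent In this section, $N$ is connected and is obtained by an oriented $0$-surgery from a manifold $N'$ that admits positive scalar curvature. Thus either $N'$ has two components and $N$ is their connected sum, or $N=N'\#(S^2\times S^1)$.

For a filling $X'$ of $N'$, let $H(X')$ be the filling of $N$ obtained by attaching the corresponding one-handle. Then $H(X')$ is admissible if and only if $X'$ is. Indeed, in an admissible filling a properly embedded three-disc separates exactly when its boundary does. The fundamental groups of the filling and of its boundary therefore change by the same free product. Moreover, the universal cover of $H(X')$ is a tree of universal covers of the components of $X'$, glued along discs.

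\begin{thm}\label{thm: excision}
There are metrics $\hat g$ on $N$ and $\hat g'$ on $N'$, with scalar curvature at least $6-\eta_0$, such that for each admissible filling $X$ of $N$,
\[
\deg(X,\hat g)=\sum_{H(X')=X}\deg(X',\hat g').
\]
\end{thm}

\subsection{Cross sections with round sheets}
Fix a small $\delta>0$. We construct $\hat g'$ and a smooth map $\psi:N'\to S^3$ with the following properties.
\begin{enumerate}
\item $R_{\hat g'}\geq6-\delta$, $\|d\psi\|\leq1+\delta$, and $\vol N'\leq2|S^3|+\delta$.
\item There are disjoint domains $S_\pm\subset N'$, called {\em sheets}, which $\psi$ maps by orientation preserving isometries onto $S^3\setminus B(\pm e_1,\delta)$.
\item If we remove the hemispheres $\{\pm\psi_1<0\}$ from $S_\pm$ and identify the two equators by $\psi$, we obtain $N$.
\end{enumerate}
Start with a very small metric of positive scalar curvature on $N'$. Join the two surgery points to the poles $\pm e_1$ of two unit spheres by thin tunnels of length at least $2$. The tunnels of Gromov and Lawson \cite{GL80} can be attached inside arbitrarily small balls, with arbitrarily small volume and an arbitrarily small loss in the lower bound for the scalar curvature \cite{Swe23}. On each sphere, let $\psi$ collapse the attaching ball to the pole. Along the tunnels, let $\psi$ follow a meridian to $e_2$, and let $\psi=e_2$ on the rest.

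The operation in (3) gives a metric $\hat g$ and a map $\psi$ on $N$, with a single sheet $S_0$ that omits both polar caps. The degree of $\psi$ is the number of sheets. So Lemma \ref{lem: volume} applies to both $N$ and $N'$.

On $\R^4$, put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\vartheta=x_1/\langle x\rangle$. To the three sheets we assign the domains
\[
\Omega_\pm=\{\pm\vartheta\leq0.8\},\qquad\Omega_0=\Omega_+\cap\Omega_- .
\]
Let $c$ be a configuration over $N$ or $N'$, and let $y=y_\psi$. Over a sheet, $y-x$ decays rapidly. A {\em chart} for the sheet is a smooth map $j:\Omega\to X$ with $y\circ j={\rm id}$ which near infinity takes values over that sheet. A chart is unique if it exists, and its existence is an open condition. The charts $j_+$ and $j_-$ have disjoint images, since otherwise they would agree on the connected set $\Omega_0$.

Write $j^*g=g_E+h$, where $g_E$ is the Euclidean metric. We put
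\[
\|c\|=\max_{\text{sheets}}\ \sup_\Omega\ \langle x\rangle^4\sum_{l\leq4}|\partial^lh| .
\]
In a chart, \eqref{eqn: v and y} says that $V^l=\frac12x^l+g^{ij}\Gamma_{ij}^l$. So $Q(c)=Q_0(h)$ there, where
\begin{equation}\label{eqn: Q0}
-2Q_0(h)=g^{ij}\partial_i\partial_jh+\tfrac12x\cdot\partial h+g^{-1}*g^{-1}*\partial h*\partial h .
\end{equation}

\subsection{The coupled equation}
Let $\beta_\pm$ be smooth functions of $\vartheta$ with values in $[0,1]$, equal to $1$ for $\pm\vartheta\leq0.2$ and to $0$ for $\pm\vartheta\geq0.4$. Let $c$ be a configuration over $N'$ with charts and with small $\|c\|$. The tensors
\[
\sigma_\pm=Q_0(\beta_\pm h_\pm)-\beta_\pm Q_0(h_\pm)
\]
are supported in $T_\pm=\{0.2\leq\pm\vartheta\leq0.4\}$. We transfer each of them to the other chart. That is, we let $\Xi(c)$ be $\sigma_-$ in the chart $j_+$, $\sigma_+$ in the chart $j_-$, and zero elsewhere. A {\em coupled solution} is a configuration with $R\geq-\frac1{20}$ that solves
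\begin{equation}\label{eqn: coupled}
Q(c)=s\,\Xi(c)
\end{equation}
for some $s\in[0,1]$. At $s=0$ this is the soliton equation over $N'$. At $s=1$ it will turn out to be the soliton equation over $N$.

\begin{lem}\label{lem: coupled estimates}
Let $c$ be a coupled solution with small $\|c\|$. On $\{\pm\vartheta\leq0.7\}$, each seminorm of $h_\pm$ in $\cS$ is $O(\|c\|)$, uniformly in $\delta$. In particular $c$ is a tame $C\|c\|$-soliton. Lemmas $\ref{lem: end}$ and $\ref{lem: pointed}$ and Proposition $\ref{prop: compactness}$ hold for such solutions, except that the limits carry the limiting source term.
\end{lem}

\begin{proof}
In the chart $j_\pm$, the source is supported in $T_\mp$. Near $T_\pm$, the tensor $h_\pm(x/\sqrt t)$ therefore solves the Ricci--DeTurck flow with zero initial data. Interior estimates near $\{t+|x|^2=1\}$, as in \S\ref{subsect: spacetime}, bound $h_\pm$ in $\cS$ near $T_\pm$. This bounds both sources. The same estimates then apply on all of $\{\pm\vartheta\leq0.7\}$.

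Let $\theta=1-\beta_\pm$ in the charts and $\theta=1$ elsewhere. The spacetime is a Ricci flow where $\theta>0$. The derivatives of $\theta$ are bounded where $tv\geq C^{-1}$, because $\vartheta=x_1/\sqrt{t+|x|^2}$ in spacetime. In the proof of Lemma \ref{lem: end}, replace $\zeta$ by $\min\{\zeta,2\theta\}$. This gives the estimate near the points with $\theta>\frac12$. Near the other points it follows from the bounds for $h_\pm$. In Lemma \ref{lem: pointed}, the geometry near $\supp\sigma$ is already bounded, so the blow-up takes place in the soliton region. The rest of both compactness proofs uses only \eqref{eqn: tame}, Proposition \ref{prop: gradient} and the smallness of $\sigma$.
\end{proof}

\begin{lem}\label{lem: coupled degree}
The construction of \S$\ref{subsect: degree}$, including \eqref{eqn: homotopy}, applies to \eqref{eqn: coupled}.
\end{lem}

\begin{proof}
To make $\Xi$ smooth, we adjust the slice at a solution $\bar c$ so that $y$ does not move near $T_+\cup T_-$. Use $x=\bar y$ as coordinates in both charts. Let $\kappa$ be a cutoff depending on $\vartheta$, equal to $0$ on $j_\pm\{\pm\vartheta\leq0.5\}$, and equal to $1$ outside the sets $j_\pm\{\pm\vartheta<0.7\}$. For small $(g-\bar g,z)\in D^k_a\times D^{k+1}_a$, where $z$ has values in $\R^4$, set
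\[
y=\bar y+\kappa z,\qquad\phi=x-(1-\kappa)z,
\]
with $\phi={\rm id}$ outside the charts. Define $V$ by \eqref{eqn: gauge}, and add $(\Delta_V-\frac12)y=0$ to the equations. This is a reparametrization of the DeTurck slice. Indeed, if $\tilde c$ lies in that slice and has the function $\tilde y$, then the corresponding point is $\phi^*\tilde c$, where $\phi$ is determined pointwise by $\kappa\phi+(1-\kappa)\tilde y\circ\phi=x$.

Now $\Xi$ is a fixed differential expression in $g$, and the system is a smooth map to $H^k_a\times H^{k+1}_a$. Solutions lie in $\cS$ by the two-stage argument of Lemma \ref{lem: coupled estimates}. In terms of the variations of $\tilde g$ and $\tilde y$, the linearization is $P+sK$. Here $P$ is a compact perturbation of $(-\frac12L)\oplus(\Delta_V-\frac12)$, and $K$ comes from $\Xi$. Let $\rho$ be a cutoff depending on $\vartheta$, equal to $1$ on $j_\pm(T_\pm)$ and to $0$ on $j_\pm(T_\mp)$. Then $K=K\rho$ and $\rho K=0$. The commutator $[P,\rho]$ is compact, as it has lower order and decaying coefficients. So for a parametrix $G$ of $P$, modulo compact operators,
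\[
KGK=K\rho GK\equiv KG\rho K=0 .
\]
Hence $P+sK$ is Fredholm for all $s$, and its index is zero.

Finally, let $\omega$ be a cokernel element that annihilates all the perturbations. We may eliminate $y$, since its equation is uniquely solvable. Outside $j_\pm(T_\pm)$, the source $K^*\omega$ vanishes. It remains to allow enough perturbations there. Besides the tensors $y_\Psi^*e$, we admit arbitrary smooth compactly supported tensors in the two regions $j_\pm\{\pm\vartheta<0.5\}$. Then the tensor component of $\omega$ vanishes on $j_\pm(T_\mp)$. So it annihilates the range of $K$, and also the Lie derivatives of $\bar\sigma$ that enter $P$. It therefore lies in the cokernel of $L$, and unique continuation applies as before.
\end{proof}

\subsection{Almost flatness of the sheets}
The following estimate keeps the solutions of \eqref{eqn: coupled} inside the region where the equation is defined.

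\begin{prop}\label{prop: flatness}
\begin{enumerate}
\item For each $\epsilon>0$, if $\delta$ is small enough, then every soliton over $N$ or $N'$ with $R\geq-\frac1{20}$ has charts and satisfies $\|c\|<\epsilon$.
\item There is $\eta_1>0$, independent of $\delta$, such that every coupled solution with $\|c\|\leq\eta_1$ satisfies $\|c\|\leq\delta/\eta_1$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), consider any sequence of solitons $c_i$ with $\delta_i\to0$. If (2) fails, there are coupled solutions with
\[
\epsilon_i:=\|c_i\|\to0,\qquad\delta_i/\epsilon_i\to0,\qquad s_i\to s .
\]
Fix a sheet. Let $A\subset\R^4$ be the union of the closed rays through the poles that it omits, and let
\[
\mathcal O=(\R^4\times[0,\infty))\setminus(A\times\{0\}).
\]

\noindent{\bf Step 1.} We show that in both cases $y_i$ has an inverse branch such that $h_i(x/\sqrt t)$ is defined on an exhaustion of $\mathcal O$ and tends to zero in $C^\infty_{\rm loc}(\mathcal O)$.

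The cones are flat over the sheet. So Lemma \ref{lem: end} gives uniform bounds, for a short time, near any compact subset of $(\R^4\setminus A)\times\{0\}$. There $\sqrt t\,y_i$ solves the heat equation, has bounded gradient, and equals $x$ initially. So it is a coordinate system with uniform $C^\infty$ bounds for a short time. By scaling, we have an inverse branch of $y_i$ over the points that make a definite angle with $A$ and are far enough from the origin.

Take a base point in this branch, and apply Lemma \ref{lem: pointed}. We obtain a complete connected orbifold solution of \eqref{eqn: soliton} and a limit map $y$ with $\|dy\|\leq1$. In case (1), Lemma \ref{lem: volume} gives $\det dy=1$. In case (2), the function $|\nabla\langle y,e\rangle|^2\leq1$ is $\Delta_V$-subharmonic for each unit vector $e$, and it equals $1$ in the chart. So it equals $1$ everywhere. In both cases $dy$ is an isometry at each point. Thus there are no orbifold points, and $y$ is an isometry onto $\R^4$.

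It follows that the branches extend over larger and larger balls, and that $h_i\to0$ on compact sets. Together with the uniform bounds up to $t=0$, this proves the claim. By Taylor's formula at $t=0$, the norm $\|c\|$ is controlled by finitely many derivatives of $h(x/\sqrt t)$ on a compact subset of $\mathcal O$. This proves (1).

\noindent{\bf Step 2.} In case (2), we show that $h_i/\epsilon_i$ is bounded in $C^\infty_{\rm loc}(\mathcal O)$.

Extend $h_i(x/\sqrt t)$ by zero to negative times, away from $A$. For a unit covector $e$, Lemma \ref{lem: y} shows that
\[
z_i=1-g_i^{-1}(e,e)+C\epsilon_i\geq0 .
\]
By \eqref{eqn: Bochner} and Lemma \ref{lem: coupled estimates}, in the coordinates $(x,t)$,
\[
\Big(\frac{\partial}{\partial t}-g_i^{jl}\partial_j\partial_l\Big)z_i\geq-O(\epsilon_i)
\]
on compact sets. Moreover $z_i\leq C\epsilon_i$ at $x=0$ for all $t>0$. A chain of weak parabolic Harnack inequalities, ending at $x=0$ at a late time, gives $z_i=O(\epsilon_i)$ in $L^1_{\rm loc}$. Hence $h_i=O(\epsilon_i)$ in $L^1_{\rm loc}$. By Step 1, we can regard \eqref{eqn: Q0} as a linear parabolic system for $h_i$ with uniformly smooth coefficients. Its source is $O(\epsilon_i)$ with all derivatives. Interior estimates now prove the claim.

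Passing to a subsequence, we obtain limits $k_\pm$ on $\R^4$ for the two sheets. They are not both zero, since $\|c_i\|=\epsilon_i$. They satisfy
\begin{equation}\label{eqn: linearized}
\Delta_0k_\pm=s[\Delta_0,\beta_\mp]k_\mp\in\cS .
\end{equation}
From $z_i\geq0$ and Proposition \ref{prop: scalar} we also get
\begin{equation}\label{eqn: one-sided}
k_\pm\geq-Cg_E,\qquad R'(k_\pm):=\dv\dv k_\pm-\Delta\tr k_\pm\geq-C .
\end{equation}

\noindent{\bf Step 3.} We show that $k_\pm\in\cS$, so that nothing remains of the necks.

Consider $k_+$. Subtract the solution in $\cS$ of $\Delta_0k=s[\Delta_0,\beta_-]k_-$, and call the difference $k$. It still satisfies \eqref{eqn: one-sided}. The tensor $k(x/\sqrt t)$ solves the heat equation, is bounded below, and has zero initial values away from the ray $A$. By Widder's representation theorem, it is the heat flow of a nonnegative matrix valued measure on $A$. Scale invariance determines this measure up to a constant matrix $M\geq0$:
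\[
k(x)=M\int_0^\infty\rho^3e^{-|x-\rho e_1|^2/4}\,d\rho .
\]
Write $x=(x_1,x')$. As $x_1\to\infty$, the function $x_1^{-3}R'(k)$ converges to a positive multiple of
\[
\sum_{j,l\geq2}\big(M_{jl}-(\tr M)\delta_{jl}\big)\,\partial_j\partial_le^{-|x'|^2/4}.
\]
This is nonnegative by \eqref{eqn: one-sided}, and its integral over $\R^3$ is zero. So $M_{jl}=(\tr M)\delta_{jl}$ for $j,l\geq2$. Taking the trace gives $M_{11}=-2\tr M$. Since $M\geq0$, we get $M=0$. The same argument applies to $k_-$.

\noindent{\bf Step 4.} On the support of $1-\beta_\mp$ we have $\Delta_0k_\mp=0$. So \eqref{eqn: linearized} can be written as
\[
\Delta_0\big(k_\pm+s(1-\beta_\mp)k_\mp\big)=0 .
\]
By Step 3 and the maximum principle, $k_\pm=-s(1-\beta_\mp)k_\mp$. As $(1-\beta_+)(1-\beta_-)=0$, we conclude that $k_+=k_-=0$. This contradiction proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm: excision}}
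Fix $\delta$ much smaller than $\eta_1^2$, and so small that Proposition \ref{prop: flatness}(1) holds with $\epsilon$ much smaller than $\eta_1$. Let $Z$ be the set of coupled solutions $(c,s)$ with $\|c\|\leq\eta_1$. It is compact by Lemma \ref{lem: coupled estimates}. It is open among all solutions of \eqref{eqn: coupled} by Propositions \ref{prop: scalar} and \ref{prop: flatness}(2). By Proposition \ref{prop: flatness}(1), $Z_0$ consists of all solitons over $N'$ with $R\geq-\frac1{20}$. So \eqref{eqn: homotopy} shows that the part of $Z_1$ with filling $X'$ has degree $\deg(X',\hat g')$. It remains to identify $Z_1$ with the set of solitons over $N$, and to compare the degrees.

\noindent{\bf Step 1. Gluing and cutting.}
Let $E$ be a finite dimensional space of smooth tensors with compact support in $\{|\vartheta|<0.1\}$. Over $N$, we perturb the soliton equation to $Q_0(h)=e$ in the chart. By unique continuation we can choose $E$ transverse. Over $N'$, we perturb \eqref{eqn: coupled} at $s=1$ to
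\begin{equation}\label{eqn: perturbed}
Q_0(h_\pm)=\sigma_\mp+e .
\end{equation}
For a solution of \eqref{eqn: perturbed}, we have on all of $\R^4$
\[
Q_0(\beta_\pm h_\pm)=\sigma_\pm+\beta_\pm(\sigma_\mp+e)=\sigma_++\sigma_-+e .
\]
Now $-\int\langle\Delta_0d,d\rangle=\int(|\partial d|^2+|d|^2)$ for $d\in\cS$. By \eqref{eqn: Q0} and integration by parts, $Q_0$ and its linearization are therefore injective on the $C^2$-small elements of $\cS$. Hence
\begin{equation}\label{eqn: match}
\beta_+h_+=\beta_-h_- .
\end{equation}
In particular $h_+=h_-$ for $|\vartheta|\leq0.2$. Remove the half-spaces $j_\pm\{\pm x_1<0\}$ and glue along $\{x_1=0\}$. We get a solution of the perturbed equation over $N$. Its filling is $H(X')$, by the uniqueness of collars. The functions $y$ glue to a solution of \eqref{eqn: v and y}, so the glued chart is the chart of the new configuration.

Conversely, take a solution over $N$ with small chart metric $g_E+h$. Cut along $\{x_1=0\}$, attach two half-spaces, and put $h_\pm=\beta_\mp h$ on $\Omega_\pm$. In the charts, put $y=x$ and $V^l=\frac12x^l+g^{ij}\Gamma^l_{ij}$. On $T_\mp$ we have $h_\mp=h$ and $Q_0(h)=0$, so \eqref{eqn: perturbed} holds. By \eqref{eqn: match}, the two constructions are inverse to each other.

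Both constructions are continuous, and they preserve admissibility and the condition $R\geq-\frac1{20}$. By Proposition \ref{prop: flatness}, they identify $Z_1$ with the set of all solitons over $N$ with $R\geq-\frac1{20}$. Near these sets they identify the two spaces $\mathcal M_E$, compatibly with the projections to $E$.

\noindent{\bf Step 2. Transversality.}
We check that $E$ is also transverse for \eqref{eqn: perturbed}. Let $(\dot c,\dot e)$ lie in the kernel of the linearization, in the slice of Lemma \ref{lem: coupled degree}. The linearized argument of Step 1 gives $\beta_+\dot h_+=\beta_-\dot h_-$. So $(\dot c,\dot e)$ glues to a solution of the linearized problem over $N$.

Suppose that the glued solution is the Lie derivative along a vector field $\xi\in\cS$. For $|\vartheta|\leq0.5$ we have $dy(\xi)=\dot y=0$. So $\xi$ and $\dot h$ vanish there, and $\dot h_\pm=\beta_\mp\dot h$ vanishes on the attached half-spaces. Thus $\dot c$ is itself a Lie derivative. As it is tangent to the slice, it is zero.

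The kernel therefore injects into the kernel over $N$, taken modulo Lie derivatives, which has dimension $\dim E$. Since the index is $\dim E$, the linearization is onto. So both degrees are computed by the same map $\mathcal M_E\to E$. This completes the proof.
\qed

\section{Existence of expanding solitons}\label{section: existence}

\noindent In this section, we compute the degree and prove Theorem \ref{thm: main}.

\subsection{Cones of nonnegative scalar curvature}

\begin{thm}\label{thm: degree}
Let $N$ be connected and $R_{\hat g}\geq6-\eta_0$. Then $\sum_X\deg(X,\hat g)=1$, and $\deg(X,\hat g)=0$ unless $X$ is diffeomorphic to a handlebody.
\end{thm}

\begin{proof}
By Marques \cite{Mar12}, any two metrics of positive scalar curvature on a closed orientable three-manifold are joined by a path of such metrics, after pulling back one of them by a diffeomorphism. By scaling, the path can be kept in $\{R_{\hat g}\geq6-\eta_0\}$. The statement is invariant under such paths and under diffeomorphisms of $N$. So it suffices to prove it for one metric on each $N$.

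The manifold $N$ is obtained from a disjoint union of spherical space forms by finitely many oriented $0$-surgeries. We argue by induction on their number. If there are none, we use Corollary \ref{cor: space form}. Otherwise, let $N'$ be the manifold before the last surgery. By induction and multiplicativity, the degrees of the fillings of $N'$ add up to $1$, and only unions of handlebodies contribute. Attaching the one-handle to such a filling gives a handlebody. Now apply Theorem \ref{thm: excision}.
\end{proof}

If $R_{\hat g}\geq6$, Theorem \ref{thm: degree} gives a soliton on a handlebody. It is gradient by Proposition \ref{prop: gradient}. It has $R\geq0$ by Proposition \ref{prop: scalar} with $\eta=\delta=0$. This proves Theorem \ref{thm: main} for cones of nonnegative scalar curvature.

\subsection{Cross sections of positive scalar curvature}
For wide cones we need another open and closed condition that implies tameness. We use a gradient comparison, in the style of Modica \cite{Mod85}, with Bryant's expanders \cite{Bry05}, \cite[Chapter 1]{C07}.

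For each $v_0\in(0,2)$ there is a rotationally symmetric, asymptotically conical soliton on $\R^4$ with negative sectional curvature and $\min v=v_0$. As $v_0\to0$, these solitons converge on compact sets to hyperbolic space. Since their warping functions are convex, the radius $\ell$ of the cross section tends to infinity. Given $\hat g$ with $R_{\hat g}>0$, we fix such a model with $6/\ell^2<\min R_{\hat g}$.

On the model, write $|\nabla v|^2=\mathsf P(v)$ and $R=\mathsf R(v)<0$. Let $\mathsf a(v)$ and $\mathsf b(v)$ be the radial and tangential eigenvalues of $\nabla^2v$. These functions and $\mathsf c=(\mathsf a-\mathsf b)/\mathsf P$ are smooth on $[v_0,\infty)$. By \eqref{eqn: Bochner} and \eqref{eqn: gradient identities},
\[
\mathsf P'=2\mathsf a,\qquad v-\mathsf P=\mathsf a+3\mathsf b,\qquad\mathsf P\mathsf P''+v\mathsf P'=\mathsf P+2\mathsf a^2+6\mathsf b^2 .
\]

\begin{lem}\label{lem: Bryant}
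Suppose that a soliton over a cross section with scalar curvature greater than $6/\ell^2$ satisfies
\begin{equation}\label{eqn: Bryant}
v\geq v_0,\qquad F:=\mathsf P(v)-|\nabla v|^2=R-\mathsf R(v)\geq0 .
\end{equation}
Then $v>v_0$ and $\inf vF>0$. If the cross section has scalar curvature greater than $6$, then $R\geq0$.
\end{lem}

\begin{proof}
By \eqref{eqn: Bochner} and the model equations,
\[
\Delta_VF=(1-\mathsf P'')F+2\big(\mathsf a^2+3\mathsf b^2-|\nabla^2v|^2\big).
\]
Let $T=\mathsf b\,g+\mathsf c\,dv\otimes dv$. We have
\[
\Delta v=\mathsf a+3\mathsf b+F,\qquad\nabla^2v(\nabla v,\nabla v)=\mathsf a(\mathsf P-F)-\tfrac12\langle\nabla F,\nabla v\rangle .
\]
So locally both $\langle\nabla^2v,T\rangle$ and $|T|^2$ equal $\mathsf a^2+3\mathsf b^2+O(F+|\nabla F|)$. From $|\nabla^2v|^2\geq2\langle\nabla^2v,T\rangle-|T|^2$ we obtain
\[
\Delta_VF\leq C(F+|\nabla F|)
\]
on compact sets. At infinity, $4vF$ tends to the scalar curvature of the cross section minus $6/\ell^2$, which is positive. The strong maximum principle gives $F>0$. In particular $\mathsf P(v)>0$, so $v>v_0$.

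For the last statement, compare \cite{Cha23}. The function $f=\max\{-R,0\}$ has compact support, and $f<2$. By \eqref{eqn: R}, $\Delta_Vf\geq-f+\frac12f^2$ in the sense of distributions. We integrate, using $\dv V=2-f$ where $f>0$. This gives $\int f(2-f)\leq0$, so $f=0$.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm: main}.}
Consider the metrics $\lambda^2\hat g$ for $\lambda_0\leq\lambda\leq1$, where $R_{\lambda_0^2\hat g}>6$. By Theorem \ref{thm: degree}, there is a handlebody $X$ with $\deg(X,\lambda_0^2\hat g)=1$. Let $Z$ be the set of solitons on $X$ over this family that satisfy \eqref{eqn: Bryant}. They are uniformly tame, because $v\mathsf R(v)$ is bounded. So $Z$ is compact by Proposition \ref{prop: compactness}. It is open by Lemma \ref{lem: Bryant}.

At $\lambda=\lambda_0$, the conditions \eqref{eqn: Bryant}, $R\geq0$ and $R\geq-\frac1{20}$ are equivalent. This follows from Lemma \ref{lem: Bryant}, Proposition \ref{prop: scalar} and \eqref{eqn: gradient identities}. Hence $\deg Z_{\lambda_0}=1$. By \eqref{eqn: homotopy}, $Z_1$ is nonempty. Its elements are gradient by Proposition \ref{prop: gradient}.
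\qed

\section{Ricci flow on manifolds with isolated conical singularities}\label{section: flow}

\noindent In this section, we prove Theorem \ref{thm: flow}. For simplicity of notation we assume that there is one singular point. Let $(X,g_X,V)$ be a soliton for its cone, normalized by $\iota$ so that $V=V_0$ on the end. Let $-\frac12L$ be the linearized operator of \S\ref{subsect: degree}. As in constructions of unstable manifolds, such as \cite{DOS26}, we prescribe a decay rate in the past and do not solve an initial value problem.

\noindent{\bf Step 1. The linear problem.}
For ${\rm Re}\,\mu\geq0$ we have
\[
|\mu|\,\|h\|_{L^2(K)}\leq C\big(\|h\|_{H^{k+2}_a}+\|(L-\mu)h\|_{H^k_a}\big).
\]
Together with \eqref{eqn: linear}, this shows that $(L-\mu)^{-1}:H^k_a\to H^{k+2}_a$ exists and is uniformly bounded for large $|\mu|$. By the analytic Fredholm theorem, the exceptional values of $\mu$ with positive real part are discrete. Choose $\mu_0\in(0,\alpha/2)$ so that none of them has real part $\mu_0$. Put
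\[
\mathcal H^k=e^{\mu_0s}\,W^{1,2}(\R_s;H^k_a).
\]
By the Fourier transform in $s$, the operator $\partial_s-L$ has a bounded right inverse $\mathcal H^k\to\mathcal H^{k+2}$.

\noindent{\bf Step 2. A flow near the singular point.}
Let $\varphi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\epsilon$, put $\gamma'=\gamma+\varphi(r/\epsilon)(g-\gamma)$. The coefficients of its formal Ricci flow satisfy
\[
|r^{2j+i}\nabla^i(\gamma'_j-\gamma_j)|\leq C_{ij}r^\alpha,
\]
uniformly in $\epsilon$, and the differences vanish for $r\geq2\epsilon$. Add to the self-similar flow of $X$ the Borel sum
\[
\sum_j\varphi(K_jt/r^2)\,t^j(\gamma'_j-\gamma_j),
\]
where $K_j$ is large and increases rapidly. In the self-similar variables, with $s=\log t$, we get metrics $\tilde g(s)$ on $X$. They satisfy $\tilde g-g_X=O(\epsilon^\alpha)$ with all derivatives. The error
\[
f=-\partial_s\tilde g-2Q(\tilde g,V)
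\]
and its $s$-derivatives are $O(e^{\alpha s/2})$ in $\cS$, and they vanish for $e^{s/2}\geq2\epsilon$. So $\|f\|_{\mathcal H^k}\leq C\epsilon^{\alpha-2\mu_0}$.

The rescaled Ricci--DeTurck equation for $\tilde g+h$, with background $\tilde g$, has the form
\[
(\partial_s-L)h=f+\mathcal E(h).
\]
The unbounded drift is entirely contained in $L$. We cut off $\mathcal E$ for $s\geq0$. Then $\mathcal E:\mathcal H^{k+2}\to\mathcal H^k$ has Lipschitz constant $O(\epsilon^\alpha+\|h\|)$, and $\mathcal E(0)=0$. For small $\epsilon$, the contraction principle gives a small solution.

Return to the original variables. Away from the singular point, $h$ vanishes to high order at $t=0$, since $a$ is large. By parabolic regularity, it is smooth there and vanishes to infinite order. So does the DeTurck vector field. The flow satisfies $|\nabla^j\Rm|\leq C_jt^{-1-j/2}$.

\noindent{\bf Step 3. A flow on the closed orbifold.}
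On $\{\epsilon/2\leq r\leq\epsilon\}$, patch this flow to a Borel sum of the formal Ricci flow of $g$ on the rest of $M$. The two have the same Taylor series at $t=0$. Cut off the DeTurck vector field in the same region, and pull back by its flow. We obtain metrics $\bar g(t)$ on the closed orbifold which satisfy the same curvature bounds, and which solve the Ricci flow up to an error $O(t^\infty)$ with all derivatives.

Now solve the Ricci--DeTurck flow with background $\bar g(t)$, starting from $\bar g(t_i)$ at times $t_i\to0$. As long as the difference $d$ between the solution and $\bar g$ is small, it satisfies
\[
(\partial_t-g^{jl}\bar\nabla_j\bar\nabla_l)|d|^2\leq\frac Ct|d|^2+C_mt^m
\]
for every $m$. For $m>C$, the maximum principle gives $|d|^2\leq C_mt^{m+1}$, independently of $i$. So the solutions exist up to a uniform time $T$. By interior estimates, they subconverge to a solution on $(0,T]$ with $d=O(t^\infty)$ with all derivatives.

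Removing the DeTurck vector field gives a Ricci flow with $|\Rm|\leq C/t$. It converges smoothly to $g$ along the worldlines that start in the regular part. For small $\rho$, the complement of the worldlines starting outside $\{r\leq\rho\}$ has diameter $O(\rho)$ as $t\to0$. This gives the Gromov--Hausdorff convergence, and completes the proof of Theorem \ref{thm: flow}.
\qed

\end{document}
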